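\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Existence of Superscars in All Oblique Channels of a Typical Barrier Billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every aspect ratio and barrier length of the symmetric barrier billiard, individual eigenfunctions are proved to converge in norm to the superscar states of Bogomolny and Schmit. This holds for every periodic orbit channel that is not parallel to a wall and for every transverse quantum number, along a set of longitudinal quantum numbers of density one. The eigenvalues approach the predicted ones on the scale of the mean level spacing. The proof rests on a flux balance between wave functions of differently shaped billiards.
\end{abstract}

\maketitle

A polygonal billiard with rational angles is called pseudointegrable if its invariant surfaces have genus larger than one \cite{RB}. Its periodic orbits fill periodic orbit channels (POCs). These are bounded by singular diagonals (SDs), which are straight lines through diffractive corners. Bogomolny and Schmit argued that a row of such corners reflects a grazing wave like a Dirichlet wall, so that each POC supports long-lived states, the superscars \cite{BS03,BS04}. Superscars were then observed in a microwave barrier billiard, among its first 700 or so modes \cite{Exp}, and numerically at higher energies \cite{BS04,Bog21}. Whether exact eigenfunctions take this form at arbitrarily high energy is a harder question, because a long-lived state may be shared among many close levels.

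Rigorously, almost all eigenfunctions of a rational polygon are equidistributed in position \cite{MR}. Quasimodes living in POCs have been constructed \cite{Hil,FU}, and localization of true eigenfunctions in momentum is known for a point scatterer \cite{KU}. By varying the shape, Hassell proved that almost every stadium has eigenfunctions with positive weight on the bouncing ball orbits \cite{Has}. Li and Zworski recently obtained full weight for almost every stretched stadium, though not convergence to an individual quasimode \cite{LZ}. For bouncing ball orbits, stretching the billiard moves all levels in the same direction relative to the scar energy. For an oblique POC this monotonicity is lost. The purpose of this letter is to prove that in the barrier billiard the overlap between a superscar and a single eigenfunction nevertheless tends to one, for all oblique POCs at once. The idea of averaging over the shape is taken from \cite{Has}.

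The billiard is the rectangle $0<x<l_x$, $0<y<l_y$ with the barrier $x=l_x/2$, $0\le y\le\beta l_y$. We solve $-\Delta u=Eu$ with Dirichlet conditions on the walls and the barrier. The antisymmetric modes are those of a rectangle, so ``eigenfunction'' and ``level'' will refer to the symmetric ones. These live on the half billiard $x<l_x/2$, with the Neumann condition above the barrier. Extend them as odd functions of $x$ and of $y$. They then solve the Helmholtz equation on the torus with periods $l_x$ and $2l_y$, provided that the edges $x=\pm l_x/2$ are glued with a change of sign for $\beta l_y<|y|\le l_y$. The torus thus carries Aharonov-Bohm half fluxes at $(l_x/2,\pm\beta l_y)$, a familiar way of describing mixed boundary conditions (see e.g.\ \cite{AFL}). The eigenfunctions are even under the inversion $(x,y)\to(-x,-y)$ and odd under the reflection $\mathcal R:y\to-y$.

An oblique periodic direction is specified by coprime integers $M,N\ge1$. Choose the unit of length so that
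\begin{equation}
(Ml_x,\,2Nl_y)=2\pi(\cos\theta,\sin\theta),\qquad 0<\theta<\pi/2 .
\end{equation}
The shape is then described by $(\theta,\beta)$. Let $\xi$ and $\eta$ be the coordinates along $(\cos\theta,\sin\theta)$ and $(-\sin\theta,\cos\theta)$. If $M\beta\notin\mathbb Z$, the two SDs through the flux points cut the torus into two POCs, $s=1,2$, of length $2\pi$. A vector $(Xl_x,2Yl_y)$ has components $\xi=2\pi X/M+t\sin^2\theta$ and $\eta=t\sin\theta\cos\theta$, where $t=2\pi(Y/N-X/M)$. Hence the upper flux point of POC $s$ is displaced from the lower one by
\begin{equation}
(\sigma_s,w_s)=(\sigma_s^0+t_s\sin^2\theta,\ t_s\sin\theta\cos\theta),\qquad
t_1=\frac{2\pi\{M\beta\}}{MN},\qquad t_1+t_2=\frac{2\pi}{MN}.
\label{geom}
\end{equation}
Here $\sigma_s^0$ does not depend on $\theta$, and $\{\cdot\}$ is the fractional part. Each SD contains one half flux. The longitudinal wave numbers $\mu$ are therefore integers in one POC and half-odd integers in the other.

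Take a POC of width $w$, one of its wave numbers $m>0$, and an integer $n\ge1$. The inversion preserves the POC and reverses $\xi$. So, up to a factor, exactly one combination $\chi$ of the two waves $e^{\pm im\xi}\sin(\pi n\eta/w)$, $0<\eta<w$, is even under it. Normalize $\chi$ and extend it by zero. The folded superscar state of \cite{BS04,Exp} and its energy are
\begin{equation}
\Psi_{m,n}=\frac{\chi-\mathcal R\chi}{\|\chi-\mathcal R\chi\|},\qquad E_{m,n}=m^2+\Big(\frac{\pi n}{w}\Big)^2 .
\end{equation}
The denominator tends to $\sqrt2$ by the Riemann-Lebesgue lemma. Our result is the following.

\emph{For almost every $(l_x/l_y,\beta)$, every oblique POC and every $n\ge1$, there is a set of density one among the wave numbers $m$ of the POC with these properties. The interval $|E-E_{m,n}|\le m^{-1/300}$ contains exactly one level, this level is simple, and its normalized eigenfunction $u_{m,n}$ satisfies}
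\begin{equation}
|\langle u_{m,n},\Psi_{m,n}\rangle|\to1\qquad(m\to\infty).
\label{main}
\end{equation}

Two things have to be shown: (i) the SDs act as Dirichlet walls for the waves $\mu=\pm m$, and (ii) eigenfunctions near $E_{m,n}$ contain only these waves and their mirror images. Both will follow from a flux balance across the SDs, whose error is controlled by the wave function at the barrier tip.

Fix $M$, $N$, the POC and $n$. Restrict $(\theta,\beta)$ to a small closed rectangle on which $\theta\ne\pi/4$ and $M\beta\notin\mathbb Z$. A \emph{mean} is an integral over this rectangle, and all estimates hold uniformly on a slightly larger one. Put $K=\ln m$. We write $A\lesssim B$ for $|A|\le CK^CB$ with a constant $C$, while $O(\cdot)$ contains no logarithms. It suffices to prove the assertions outside a parameter set of measure $O(K^{-2})$ for each large $m$. Indeed, the fraction of exceptional $m$ in $[2^r,2^{r+1})$ then has mean $O(r^{-2})$. This is summable, so the fraction tends to zero almost everywhere. Countably many choices of rectangle, POC and $n$ give the full statement.

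A \emph{packet} with centre $k^2$ and half-width $W$ is a combination $u$, with $\|u\|\le1$, of the orthonormal eigenfunctions $u_\lambda$ with $|E_\lambda-k^2|\le W$. This interval will always lie in the \emph{wide window} $|E-m^2|\le K$. Packets with $k=m$ and $W=K$ are called wide. The remainder $q=(-\Delta-k^2)u$ obeys $\|q\|\le W$ and $\|\nabla q\|=O(mW)$.

We begin at the barrier tip. In this paragraph and the next, norms refer to the half billiard, which changes only constants. In polar coordinates with the angle measured from the barrier, the Bessel expansion of a packet gives
\begin{equation}
u=c\,\varrho^{1/2}\sin(\vartheta/2)+d\,\varrho^{3/2}\sin(3\vartheta/2)+O(\varrho^{5/2}).
\label{tip}
\end{equation}
Moving the tip by a change of the variable $y$ produces an analytic family of quadratic forms, so the levels form analytic branches in $\beta$ \cite{Kato}. The derivative of a branch is the flux of the divergence-free stress tensor through a small semicircle around the tip. Inserting (\ref{tip}) gives the energy release formula of fracture mechanics \cite{Rice},
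\begin{equation}
\partial_\beta E_\lambda=\tfrac{\pi}{4}\,l_y\,c_\lambda^2 .
\label{had}
\end{equation}
The levels lie between those of the separable problems $\beta=0$ and $\beta=1$. Weyl's law therefore holds with a uniform remainder $O(1+\sqrt E)$. In particular, the wide window contains $O(m)$ levels, and only $O(1+\sqrt E)$ branches cross a given $E$ as $\beta$ varies. By (\ref{had}), for any function $\Theta\ge0$,
\[
\int\sum_\lambda c_\lambda^2\,\Theta(E_\lambda)\,d\beta\le C\int_0^\infty\Theta(E)(1+\sqrt E)\,dE .
\]
The same holds for the auxiliary problem with Neumann conditions on $y=0$ and $y=l_y$, whose eigendata we denote by $E^{\rm a}_\lambda$, $u^{\rm a}_\lambda$, $c^{\rm a}_\lambda$. Consequently
\begin{equation}
\Lambda=\sum_{\text{both problems}}\frac{m\,c_\lambda^2}{(1+|E_\lambda-m^2|)(E_\lambda+m^2)}
\end{equation}
has mean $O(K)$. The parameter set $\mathcal G(T)=\{\Lambda\le T\}$, $T\ge1$, thus has a complement of measure $O(K/T)$.

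On $\mathcal G(T)$ every wide packet satisfies
\begin{equation}
c\lesssim(mT)^{1/2},\qquad d\lesssim(mT)^{3/2}.
\label{cd}
\end{equation}
The first bound is the Cauchy-Schwarz inequality. For the second, let $h$ solve $(-\Delta+m^2)h=0$ with the auxiliary boundary conditions and the singularity $\varrho^{-1/2}\sin(\vartheta/2)$. It equals $\varrho^{-1/2}e^{-m\varrho}\sin(\vartheta/2)$, cut off at a fixed radius, plus an exponentially small regular correction. The function $v=\partial_yu-ch/2$ lies in the domain of the auxiliary Laplacian. Its norm is $O(m+|c|)$, and its tip coefficient is $c(v)=-3d/2+O(m|c|)$. On that domain Green's formula gives $\langle(-\Delta+m^2)v,h\rangle=\frac\pi2c(v)$. Hence
\[
\langle u^{\rm a}_\lambda,h\rangle=\frac{\pi c^{\rm a}_\lambda}{2(E^{\rm a}_\lambda+m^2)},\qquad
c(v)=\sum_\lambda c^{\rm a}_\lambda\langle v,u^{\rm a}_\lambda\rangle .
\]
Since $(-\Delta-m^2)v=\partial_yq+cm^2h$, we have
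\[
(1+|E^{\rm a}_\lambda-m^2|)\,|\langle v,u^{\rm a}_\lambda\rangle|
\le|\langle v,u^{\rm a}_\lambda\rangle|+|\langle\partial_yq,u^{\rm a}_\lambda\rangle|
+\frac{\pi m^2|c\,c^{\rm a}_\lambda|}{2(E^{\rm a}_\lambda+m^2)} .
\]
Moreover $\sum_\lambda(c_\lambda^{\rm a})^2(1+|E_\lambda^{\rm a}-m^2|)^{-2}\le2m\Lambda$. Therefore $c(v)\lesssim(m\Lambda)^{1/2}(m+|c|)+m\Lambda|c|$, which proves (\ref{cd}).

Next we expand a packet in each POC as $u=\sum_\mu u_\mu(\eta)e^{i\mu\xi}$, with the origin at the lower flux point. The value of $\mu\in\frac12\mathbb Z$ determines the POC. We have $-u_\mu''-(k^2-\mu^2)u_\mu=q_\mu$, and the numbers $\nu_\mu=\|u_\mu\|+\|q_\mu\|$ obey $\sum\nu_\mu^2\lesssim1$. There are three kinds of modes. The \emph{threshold} modes $\mu=\pm m$ satisfy $u_\mu,u_\mu'\lesssim1$. Each \emph{open} mode, $|\mu|<m$, contains two plane waves $j=(\mu,\pm)$ with wave vectors
\[
(\mu,p_j)=k(\cos\alpha_j,\sin\alpha_j),\qquad p_j=\pm\sqrt{k^2-\mu^2},\qquad p_j^2\ge m/2 .
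\]
Define their amplitudes $a_j$ by the Cauchy data at $\eta=0$. Variation of constants gives
\begin{equation}
u_\mu=\sum_\pm a_je^{ip_j\eta}+O\Big(\frac{\|q_\mu\|}{|p_j|}\Big),\qquad
u_\mu'=\sum_\pm ip_ja_je^{ip_j\eta}+O(\|q_\mu\|),\qquad \sum_j|a_j|^2=O(1).
\label{open}
\end{equation}
Referred to the upper flux point, the amplitudes are $a_je^{i\varphi_j}$ up to a fixed sign, where $\varphi_j=\mu\sigma_s+p_jw_s$. For a \emph{closed} mode, $|\mu|>m$, put $\kappa=\sqrt{\mu^2-k^2}\ge\sqrt{m/2}$. Then
\begin{equation}
u_\mu=b_0e^{-\kappa\eta}+b_1e^{-\kappa(w_s-\eta)}+\frac1{2\kappa}\int_0^{w_s}e^{-\kappa|\eta-\eta'|}q_\mu(\eta')\,d\eta',\qquad b_0,b_1=O(\kappa^{1/2}\nu_\mu).
\label{closed}
\end{equation}
Thus $\kappa|u_\mu|+|u_\mu'|$ is $O(\kappa^{3/2}\nu_\mu)$ everywhere, and $O(\kappa^{-1/2}\nu_\mu)$ at a fixed distance from the SDs. Also $u_\mu'+\kappa u_\mu$ at the lower edge and $u_\mu'-\kappa u_\mu$ at the upper edge are $O(\kappa^{-1/2}\nu_\mu)$.

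We now compare billiards of different shape. Let $u$ and $\tilde u$ be packets with the same $k$, $W$ and $\beta$, taken at angles $\theta$ and $\tilde\theta$. Choose $\gamma\ge W+1/m$ with $|c\tilde d|+|d\tilde c|\le\gamma m^2$. For wide packets on $\mathcal G(T)$ we may take $\gamma\lesssim T^2$. With a reference angle $\theta_0$ define the weights
\begin{equation}
Q_j=\sin\alpha_j\,\sin(\alpha_j+2\theta_0),\qquad V_j=\sin^2(\alpha_j+2\theta_0).
\end{equation}
The factor $\sin(\alpha_j+2\theta)$ vanishes in the directions of the mirror image of the POC. The flux balance reads
\begin{align}
\sum_jp_jQ_j\,a_j\overline{\tilde a_j}\,\big(e^{i(\varphi_j-\tilde\varphi_j)}-1\big)&\lesssim\gamma,\label{balQ}\\
\sum_jp_jV_j\,a_j\overline{\tilde a_j}\,\big(e^{i(\varphi_j-\tilde\varphi_j)}-1\big)&\lesssim1+\gamma .\label{balV}
\end{align}

To prove it, note that a narrow band around an SD, with the origin at its flux point, is the same punctured cylinder for both billiards. In the manner of Rellich \cite{Rel}, apply Green's formula on this band to the derivatives $U=-ik^{-1}\mathbf e\cdot\nabla u$ and $\tilde U=-ik^{-1}\tilde{\mathbf e}\cdot\nabla\tilde u$. In $(\xi,\eta)$ components take $\tilde{\mathbf e}=(\sin2\theta_0,\cos2\theta_0)$, with $\mathbf e=(0,1)$ for (\ref{balQ}) and $\mathbf e=\tilde{\mathbf e}$ for (\ref{balV}). The volume term is $O(W)$. On a small circle around the flux point the products of the two $\varrho^{-1/2}$ terms cancel. The products of $\varrho^{-1/2}$ and $\varrho^{1/2}$ terms leave $O(\gamma)$, and the rest vanishes with the radius.

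It remains to evaluate $\partial_\eta U\,\overline{\tilde U}-U\,\partial_\eta\overline{\tilde U}$ on the two edges of the band, mode by mode. We average the position of each edge over a fixed interval, so that $q_\mu$ enters only through its norm. By (\ref{open}), the open modes on the upper edge give $4\pi i\sum p_jQ_ja_j\overline{\tilde a_j}+O(W)$, or the same with $V_j$. Cross terms between $p_j$ and $-p_j$ cancel. On the lower edge the amplitudes carry the phases $\varphi_j$ and $\tilde\varphi_j$. The closed modes give $\lesssim1/m$, by (\ref{closed}) applied to $U$ and $\tilde U$. The threshold modes give $\lesssim1$, and $\lesssim1/m$ if $\mathbf e=(0,1)$. Adding the identities for the two SDs proves (\ref{balQ}) and (\ref{balV}).

The weight $Q_j$ makes up for the missing monotonicity. Fix $\beta$ and an interval $I\ni\theta_0$ of length $|I|\le1/m$, and denote the average over $\theta\in I$ by $\langle\cdot\rangle_I$. Choose a packet measurably for each $\theta$, with common $k$, $W$ and $\gamma$. At parameters that have been excluded, take the zero packet. By (\ref{geom}),
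\[
\varphi_j-\tilde\varphi_j=\big(\Omega_j+O(m|I|)\big)(\theta-\tilde\theta),\qquad\Omega_j=t_sk\sin(\alpha_j+2\theta_0).
\]
The products $p_j\Omega_j=t_sk^2Q_j$ have both signs, but $p_jQ_j\Omega_j\ge0$. Consider the vectors
\[
Z_\theta(j,\tau)=t_s^{1/2}Q_j\,a_j(\theta)\,e^{i\tau\Omega_j(\theta-\theta_0)},\qquad0\le\tau\le1,
\]
in $\ell^2\otimes L^2(0,1)$. Division of (\ref{balQ}) by $ik^2(\theta-\tilde\theta)$ shows that they are almost orthogonal,
\[
\langle Z_\theta,Z_{\tilde\theta}\rangle\lesssim\min\Big(1,\frac{\gamma}{m^2|\theta-\tilde\theta|}\Big)+|I| .
\]
By Schur's test, $\|\int_IzZ_\theta\,d\theta\|^2\lesssim(\gamma m^{-2}+|I|^2)\int_I|z|^2d\theta$ for any function $z(\theta)$. The $\tau$ derivative obeys the same bound, because it only introduces the bounded factors $\Omega_j/m$ and $m(\theta-\theta_0)$. Sobolev's inequality therefore allows us to set $\tau=0$, with the result
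\begin{equation}
\sum_jQ_j^2\,|\langle za_j\rangle_I|^2\lesssim\Big(\frac{\gamma}{m^2|I|}+|I|\Big)\langle|z|^2\rangle_I .
\label{avg}
\end{equation}
We shall also use the relation
\begin{equation}
\langle za_je^{i\varphi_j}\rangle_I=e^{i\varphi_j(\theta_0)}\big(\langle za_j\rangle_I+m|I|\,D_j\big),
\label{upper}
\end{equation}
in which $\sum Q_j^2|D_j|^2$ obeys the bound (\ref{avg}) and $\sum|D_j|^2=O(\langle|z|^2\rangle_I)$. To see this, expand the exponential in powers of the increments of $\sin^2\theta$ and $\sin\theta\cos\theta$, and apply (\ref{avg}) to each term.

Let $A_j$ be the maximum of $|a_j|$ over all packets, so that $A_j^2=\sum_\lambda|a_j(u_\lambda)|^2=O(1)$. Set $A_j=0$ at excluded parameters. For each $j$ apply (\ref{avg}) to the maximizing packets, with $z=\overline{a_j}$ and $|I|=\min(1,\gamma^{1/2})/m$. This gives $Q_j^2\langle A_j^2\rangle_I\lesssim(\gamma+\gamma^{1/2})/m$. Since $\sum_j\sin^{-2}\alpha_j=O(mK)$, we obtain for every $\delta>0$
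\begin{equation}
\sum_{|\sin(\alpha_j+2\theta_0)|\ge\delta}\langle A_j^2\rangle_I\lesssim\frac{\gamma+\gamma^{1/2}}{\delta^2}.
\label{weg}
\end{equation}
This bound plays the role that Wegner's estimate \cite{Weg} has for disordered systems.

For wide packets (\ref{weg}) is not small, and grazing waves need a second argument. Take wide packets on $\mathcal G(K^3)$, so that $\gamma\lesssim1$. We claim that
\begin{equation}
\text{mean of }A_{j_0}\lesssim m^{-1/36}\qquad\text{if }|p_{j_0}|\le P=m^{1/2+1/108}.
\label{graze}
\end{equation}
The idea is to compare shapes for which the fast phases $m\sigma_s$ agree modulo $2\pi$. A grazing wave then feels only the change of the widths, which has the same sign in both POCs.

Put $\epsilon=m^{-1/9}$, $R=\lceil m^{1/6}\rceil$ and $L=c_0/|p_{j_0}|$, with a small constant $c_0$. By Dirichlet's theorem, $M\beta$ lies within $\epsilon^2/B$ of a reduced fraction with denominator $B\le\epsilon^{-2}$. We may assume $B\ge1/\epsilon$, since the other values of $\beta$ have measure $O(\epsilon)$ and are negligible in (\ref{graze}). Among any $B$ consecutive multiples of $M\beta$, one is then within $2\epsilon$ of an integer. Hence there are multiples $S_r$ of $MN/m$ with
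\begin{equation}
S_r=\frac{rL}{R}+O\Big(\frac1{\epsilon^2m}\Big),\qquad mt_sS_r\in2\pi\mathbb Z+O(\epsilon)\qquad(r=1,\dots,R;\ s=1,2).
\label{shifts}
\end{equation}
The error in the first formula is $o(L/R)$. Let $I_r$ be the interval $0\le\sin^2\theta-\sin^2\theta_0-S_r\le\epsilon/m$, let $\theta_r$ be its left endpoint, and put $\omega_r=\sin\theta_r\cos\theta_r$. As $\theta\ne\pi/4$, the difference $|\omega_r-\omega_{r'}|$ is comparable to $|r-r'|L/R$.

Choose packets with $a_{j_0}=A_{j_0}$ and put $X_j^r=\langle a_j\rangle_{I_r}$. Then $\sum|X^r_j|^2=O(1)$. Equation (\ref{avg}) gives $\sum Q_j^2|X_j^r|^2\lesssim1/(\epsilon m)$, since changing the reference angle from $\theta_r$ to $\theta_0$ costs only $O(L^2)=O(1/m)$. Using $|p_j|V_j=m^2Q_j^2/|p_j|\le m|Q_j|$ when $|\sin\alpha_j|\ge|\sin(\alpha_j+2\theta_0)|$, and in fact $|p_j|V_j=m|Q_j|\,|\sin(\alpha_j+2\theta_0)|\le m|Q_j|$ for all $j$, we find
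\[
\sum_j|p_j|V_j|X_j^r|^2\lesssim(m/\epsilon)^{1/2},\qquad
\sum_{|p_j|>m^{2/3}}|p_j|V_j|X_j^r|^2\lesssim m^{1/3}/\epsilon=m^{4/9}.
\]
The same bounds hold for the $D_j$ of (\ref{upper}). For $|p_j|\le m^{2/3}$ we have $m-|\mu|\le m^{1/3}$ and $m^{1/3}L=O(\epsilon)$. So (\ref{geom}) and (\ref{shifts}) give, modulo $2\pi$,
\[
\varphi_j(\theta_r)-\varphi_j(\theta_{r'})=t_sp_j(\omega_r-\omega_{r'})+O(\epsilon).
\]
Average (\ref{balV}) over $I_r\times I_{r'}$ and use (\ref{upper}). Since $\epsilon(m/\epsilon)^{1/2}=m^{4/9}$, the result is
\begin{equation}
\sum_{|p_j|\le m^{2/3}}p_jV_jX_j^r\overline{X_j^{r'}}\big(e^{it_sp_j(\omega_r-\omega_{r'})}-1\big)\lesssim m^{4/9}.
\end{equation}
For these $j$ define $Z^r(j,\tau)=(t_sV_j)^{1/2}|p_j|X_j^re^{i\tau t_sp_j(\omega_r-\omega_1)}$. The last estimate says that $\langle Z^r,Z^{r'}\rangle\lesssim m^{4/9}/|\omega_r-\omega_{r'}|$ for $r\ne r'$. Also $\|Z^r\|^2\lesssim m/\epsilon$. Therefore
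\[
\Big\|\frac1R\sum_rZ^r\Big\|^2\lesssim\frac m{\epsilon R}+\frac{m^{4/9}}L\lesssim p_{j_0}^2\,m^{-1/18}.
\]
In the component $j_0$ all $X^r_{j_0}$ are non-negative, $V_{j_0}$ is bounded below, and the phase factors have real part at least $1/2$ if $c_0$ is small. Thus $R^{-1}\sum_r\langle A_{j_0}\rangle_{I_r}\lesssim m^{-1/36}$. Integration over $\theta_0$ and $\beta$ proves (\ref{graze}).

So far only open modes have been estimated. The others are tied to them by the matching across an SD. Let $f$ and $g$ be the values of $u$ and $\partial_\eta u$ on an SD, for $0<\xi<2\pi$, with the flux point at both ends. Put
\[
F(\zeta)=\frac1{2\pi}\int_0^{2\pi}fe^{-i\zeta\xi}d\xi,\qquad G(\zeta)=\frac1{2\pi}\int_0^{2\pi}ge^{-i\zeta\xi}d\xi .
\]
For every $\mu\in\frac12\mathbb Z$, the numbers $F(\mu)$ and $G(\mu)$ are the Cauchy data of the mode $\mu$ on the appropriate side of the SD. By (\ref{tip}), $f$ vanishes like a square root at both ends, and $f'$ and $g$ are integrable.

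We first show that \emph{the closed modes of any packet have norm $o(1)$, uniformly in the parameters}. Parseval's formula for $\int g\bar f$ can be written with either set of wave numbers. By (\ref{closed}), a closed mode contributes $-\kappa|F(\mu)|^2+O(\nu_\mu^2)$ above the SD and $+\kappa|F(\mu)|^2+O(\nu_\mu^2)$ below it. All other modes together contribute $O(m)$. Equating the two sums gives
\[
\sum_{|\mu|>m}\kappa|F(\mu)|^2=O(m),\qquad\text{and hence}\qquad\|f\|^2=O(m^{1/2}).
\]
Up to $o(1)$, the squared norm of the closed modes is at most a constant times $\sum|F(\mu)|^2/\kappa$, summed over both SDs. The terms with $|\mu|>m+J$ give $O(1/J)$, because there $\kappa^2\ge mJ$. For the other terms, consider any weak limit of the bounded family $m^{-1/4}fe^{-im\xi}$ as $m\to\infty$. Extend it by zero to a circle of length $4\pi$. Its negative Fourier coefficients vanish, since $F(\mu)=O(1)$ for open modes. A function in the Hardy space that vanishes on an arc is zero \cite{Rud}. So $F(m+\zeta)=o(m^{1/4})$ for each fixed $\zeta$, and likewise near $-m$. Letting $m\to\infty$ and then $J\to\infty$ proves the assertion.

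For the threshold modes we take $k=m$ and prove
\begin{equation}
|F(\pm m)|^2\lesssim\sum_{|\mu|<m}|a_{\mu,+}a_{\mu,-}|+m^{-1/4},
\label{wall}
\end{equation}
where the amplitudes are now defined by the Cauchy data on this SD. The entire function
\[
\Phi(\zeta)=e^{2\pi i\zeta}\big[G(\zeta)^2+(m^2-\zeta^2)F(\zeta)^2\big]
\]
is $o(e^{2\pi|{\rm Im}\,\zeta|})$ at infinity, by the Riemann-Lebesgue lemma for $g$ and $f'$. The residues of $\Phi(\zeta)/[(\zeta-m)\sin2\pi\zeta]$ therefore sum to zero, and
\[
|\Phi'(m)|\le\sum_{\mu\ne m}\frac{|\Phi(\mu)|}{|\mu-m|}.
\]
An open mode has $|\Phi(\mu)|=4(m^2-\mu^2)|a_{\mu,+}a_{\mu,-}|$. A closed mode has $|\Phi(\mu)|=|G-\kappa F|\,|G+\kappa F|=O(\kappa\nu_\mu^2)$, and $\kappa/|\mu-m|=O(m^{1/2})$. Finally $\Phi(-m)\lesssim1$. On the left, $|\Phi'(m)|=2|mF^2-GG'-\pi iG^2|$ at $\zeta=m$, with $G(m)\lesssim1$. To bound $G'(m)$, extend the function $\xi$ from $[0,2\pi]$ to a smooth $4\pi$-periodic one. This expresses $G'(m)$ as a sum of the $G(\mu)$ with coefficients that decrease rapidly in $\mu-m$. Hence $G'(m)\lesssim m^{3/4}$, by (\ref{open}) and (\ref{closed}). Division by $m$ gives (\ref{wall}), the case $-m$ being identical. The argument uses only a fixed band around the SD, so it also applies to averages of packets over $\theta$.

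We can now establish (i). On $\mathcal G(K^3)$ choose for each $\theta$ a wide packet for which $F(m)$ is non-negative and maximal. Average it over an interval of length $1/m$ and apply (\ref{wall}) to the average. Up to an error $\lesssim m^{-1/2}$ in $\ell^2$, its amplitudes are $X_j=\langle a_j\rangle_I$ above the SD and $X_j=\pm\langle a_je^{i\varphi_j}\rangle_I$ below it. By (\ref{avg}) and (\ref{upper}), $\sum|X_j|^2=O(1)$ and $\sum Q_j^2|X_j|^2\lesssim1/m$. Since $\theta\ne\pi/4$, one of the two numbers $|\sin(\pm\alpha_j+2\theta_0)|$ is bounded below. So if $|p_j|>P$, one of the two waves of the mode has $|Q_j|\ge{\rm const}\cdot P/m$. By the Cauchy-Schwarz inequality, these modes contribute $\lesssim m^{1/2}/P=m^{-1/108}$ to (\ref{wall}). There are $O(P^2/m)=O(m^{1/54})$ other open modes. By (\ref{graze}) their contribution has mean $\lesssim m^{1/54-1/36}=m^{-1/108}$. Thus the maximum of $|F(m)|$ has mean $\lesssim m^{-1/216}$ on $\mathcal G(K^3)$. The same holds for $-m$ and for the other SD. By Markov's inequality, outside a set of measure $O(K^{-2})$,
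\begin{equation}
\sum_{|E_\lambda-m^2|\le K}\Big(|(u_\lambda)_{\pm m}(0)|^2+|(u_\lambda)_{\pm m}(w)|^2\Big)\lesssim m^{-1/108}.
\label{dir}
\end{equation}

This produces a level near $E_{m,n}$. Put $W_0=m^{-1/300}$. Integration by parts across the POC expresses $(E_\lambda-E_{m,n})\langle u_\lambda,\Psi_{m,n}\rangle$ through the four boundary values in (\ref{dir}), with bounded coefficients. The levels of the wide window with $|E_\lambda-E_{m,n}|>W_0$ therefore carry a part $\lesssim m^{-1/108}W_0^{-2}$ of the weight of $\Psi_{m,n}$, which tends to zero. The weight outside the wide window also tends to zero. Indeed, replacing the sine in $\chi$ by a smooth compactly supported profile of the same parity changes $\Psi_{m,n}$ arbitrarily little. The modified state has $\|(\Delta+m^2)\Psi\|=O(1)$, and so it has weight $O(K^{-2})$ outside the wide window. Hence there is at least one level with $|E_\lambda-E_{m,n}|\le W_0$.

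To obtain (ii) we need a small value of $\gamma$ in this narrow window. Its centre moves with $\beta$, so we first bound the number $\mathcal N$ of levels in the wide window. The closed part of each eigenfunction is $o(1)$. Its threshold part has $\eta$ derivative $\lesssim1$, and thus lies within $o(1)$ of a fixed space of dimension $\lesssim1$. Summing the squared norms of the eigenfunctions and using Bessel's inequality gives $\mathcal N\lesssim1+\sum_jA_j^2$ on $\mathcal G(T)$. Apply (\ref{weg}) with $T=1/\delta=m^{1/5}$. It omits $O(m\delta)$ waves, and outside $\mathcal G(T)$ we have $\mathcal N=O(m)$. Thus
\[
\text{mean of }\mathcal N\lesssim T^2\delta^{-2}+m\delta+m/T\lesssim m^{4/5}.
\]
Now integrate $\partial_\beta(E_\lambda-E_{m,n})$ over those $\beta$ for which $|E_\lambda-E_{m,n}|\le3W_0$, and sum over the branches. The result is the integral over $|e|\le3W_0$ of the net number of branches that cross $E_{m,n}+e$. By Weyl's law it is $O(mW_0)$. Since $\partial_\beta E_{m,n}=O(1)$, Eq.~(\ref{had}) yields
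\begin{equation}
\text{mean of}\sum_{|E_\lambda-E_{m,n}|\le3W_0}c_\lambda^2\lesssim mW_0+m^{4/5}\lesssim mW_0 .
\end{equation}
After a further set of measure $O(K^{-2})$ is removed from $\mathcal G(K^3)$, this sum is $\lesssim mW_0$ at every remaining parameter. On each short interval $I\ni\theta_0$ consider packets with centre $E_{m,n}(\theta_0,\beta)$ and half-width $2W_0$. As $E_{m,n}$ varies by $O(1/m)$ on $I$, they include all eigenfunctions within $W_0$ of $E_{m,n}$. They have $c\lesssim(mW_0)^{1/2}$ and $d\lesssim m^{3/2}$, so $\gamma\lesssim W_0^{1/2}$. Equation (\ref{weg}) with $\delta=1/K$ and Markov's inequality now give, outside another set of measure $O(K^{-2})$,
\begin{equation}
\sum_{|\sin(\alpha_j+2\theta_0)|\ge1/K}A_j^2\lesssim W_0^{1/4}.
\label{pure}
\end{equation}

It remains to identify the eigenfunctions. Let $u$ be any normalized one with $|E-E_{m,n}|\le W_0$. Its threshold modes solve $-u_{\pm m}''=[(\pi n/w)^2+o(1)]u_{\pm m}$, and by (\ref{dir}) their boundary values are $o(1)$. By inversion symmetry its threshold part is therefore $b\chi+o(1)$, with a bounded number $b$. Its closed part is $o(1)$. Together with (\ref{open}) and (\ref{pure}) this gives
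\[
u=b\chi+u_*+o(1),
\]
where $u_*$ is, in each POC, a sum of plane waves whose directions tend to $\alpha=-2\theta$ or $\alpha=\pi-2\theta$. From $\mathcal Ru=-u$ we get
\begin{equation}
(b\chi+\mathcal Ru_*)+(u_*+b\mathcal R\chi)=o(1).
\label{split}
\end{equation}
Let $\mathcal C$ be half the sum of the translations by $\pm1/m$ in $\eta$. The waves in the first bracket travel asymptotically along $\pm\xi$, so $\mathcal C$ acts on it as $1$, up to $o(1)$. On the second bracket it acts as $\cos(\sin2\theta)\ne1$, up to $o(1)$. Layers of width $O(1/m)$ along the SDs and their mirror images do not matter here, since by Parseval's formula they carry weight $O(1/m)$. Applying $1-\mathcal C$ to (\ref{split}) gives $u_*=-b\mathcal R\chi+o(1)$, that is,
\[
u=b(\chi-\mathcal R\chi)+o(1).
\]
This is (\ref{main}). Two orthonormal eigenfunctions cannot both have this form, so the level is unique and simple. All excluded parameter sets have measure $O(K^{-2})$, and the proof is complete.

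To conclude, in almost every symmetric barrier billiard each oblique POC carries exact eigenfunctions that converge in norm to the folded superscar states. Their whole weight concentrates on the POC and its four momentum directions, with the transverse profile $\sin^2(\pi n\eta/w)$. In particular, for fixed $n$ the local density of states averaged over $m$, the quantity measured in \cite{Exp}, converges weakly to a delta function as the range of $m$ grows. The result does not single out a prescribed shape such as that of the experiment, and the two directions parallel to the walls have not been treated. The exponent $1/300$ has not been optimized. A proof of the predicted width of order $m^{-1/2}$ and of the Breit-Wigner shape \cite{BS04,Bog21} for oblique POCs would require finer estimates than those given here.

\end{document}
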